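\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newenvironment{proof}{\noindent {\sc Proof:}}{$\Box$ \vspace{2 ex}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\nn}[1]{\|#1\|_{\bullet}}
\begin{document}

\begin{center}
The Cutoff Window and Limit Profiles of Biased Riffle Shuffles
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
For every fixed bias, this paper finds to within a bounded number of steps the time at which repeated biased riffle shuffles become random in total variation. This sharpens Sellke's first order cutoff theorem. The answer can contain a term of order $\log\log n$ or $\log\log\log n$, and can depend on the order of the packets. The same time governs the $L^2$ distance. The limit profile is found for all shuffles with two packets, and for a large class with more. For moderate bias it is given by the partition function of a continuum directed polymer in a fractal Gaussian environment.
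\end{abstract}

\section{Introduction and Background}

Fix $a\ge2$ and a probability vector $\vec p=(p_1,\dots,p_a)$ with positive entries. A biased riffle shuffle cuts $n$ cards into $a$ packets with multinomial$(n;\vec p)$ sizes, and interleaves the packets uniformly at random. Call the resulting measure on $S_n$ $P_{n,a;\vec p}$. The model is due to Diaconis, Fill, and Pitman \cite{DFP}. Performing it $k$ times amounts to one shuffle whose parameters are the $a^k$ products $p_{x_1}\cdots p_{x_k}$ in lexicographic order (Proposition 1 of \cite{Fulman}). With $U$ the uniform distribution, write
\[ d_n(k)=\|P_{n,a;\vec p}^{*k}-U\|_{TV},\qquad \chi_n(k)=\big\|n!\,P_{n,a;\vec p}^{*k}-1\big\|_{L^2(U)}\ \ge\ 2d_n(k). \]

Put $\phi=\sum p_i^2$ and $\rho=\max p_i$. Define $\theta$, $\gamma$ and $\Lambda$ by
\[ \sum_i p_i^\theta=\phi^2,\qquad \gamma=\frac{3+\theta}{2},\qquad \Lambda=\frac{\rho^\gamma}{\phi^2}. \]
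Since $\sum p_i^4<\phi^2\le\sum p_i^3$, one has $3\le\theta<4$. Equal $p_i$ give $\Lambda=1/a$. If the $p_i$ are not all equal, let $r\rho$ be the largest one below $\rho$, so that $0<r<1$.

Fulman \cite{Fulman} proved that $d_n(k)\le\binom n2\phi^k$. Assaf, Diaconis, and Soundararajan \cite{ADS} showed that this gives the correct time for the separation and $L^\infty$ distances. Total variation is smaller. For equal $p_i$, Bayer and Diaconis \cite{BD} found a cutoff at $\frac32\log_a n$ with bounded window and a Gaussian profile. For unequal $p_i$, Lalley \cite{Lalley} identified two obstructions to mixing. Sellke \cite{Sellke} proved Lalley's conjecture that the mixing time is
\[ (1+o(1))\max\Big(\frac{\gamma}{2\log(1/\phi)},\ \frac1{\log(1/\rho)}\Big)\log n . \]
The first entry is the larger one exactly when $\Lambda<1$. Sellke, Shi, and Wang \cite{SSW} extended this first order result to general cuts. To our knowledge no bound on the window better than $o(\log n)$ has been proved for unequal $p_i$.

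Define $t_n$ as follows. The four cases cover every $\vec p$.

\begin{enumerate}
\item[(A)] If $\Lambda<1$, or if $\Lambda=1$ and $\rho\notin\{p_1,p_a\}$, then $\displaystyle t_n=\frac{\gamma\log n}{2\log(1/\phi)}$.
\item[(B)] If $\Lambda=1$ and $\rho\in\{p_1,p_a\}$, then $\displaystyle t_n=\frac{\gamma\log n+\log\log n}{2\log(1/\phi)}$.
\item[(C)] If $\Lambda>1$, and either $\rho\in\{p_1,p_a\}$ or $\rho$ is attained more than once, then $\displaystyle t_n=\frac{\log n}{\log(1/\rho)}$.
\item[(D)] If $\Lambda>1$ and $\rho$ is attained only once, at an index other than $1$ and $a$, then
\[ t_n=\frac{\log n-\log_2(1/r)\,\log\log\log n}{\log(1/\rho)}. \]
\end{enumerate}

\begin{theorem}\label{main}
For every $\vec p$,
\[ \lim_{s\to\infty}\liminf_{n\to\infty}d_n(\lfloor t_n\rfloor-s)=1,\qquad \lim_{s\to\infty}\limsup_{n\to\infty}\chi_n(\lceil t_n\rceil+s)=0 . \]
Thus total variation and $L^2$ distance both have cutoff at $t_n$ with window $O(1)$. If $\Lambda>1$ and $\rho\notin\{p_1,p_a\}$, then the inner limits already equal $1$ and $0$ for a fixed $s$.
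\end{theorem}

For example, $\vec p=(.8,.1,.1)$ has $\Lambda>1$ and mixes at time $\log n/\log(5/4)+O(1)$. The rearrangement $(.1,.8,.1)$ mixes at time $(\log n-3\log\log\log n)/\log(5/4)+O(1)$.

Section \ref{profile} computes the limit of $d_n(k)$ inside the window in three settings: when $\Lambda<1$, in case (B), and in case (C) with a unique largest $p_i$. These include every shuffle with $a=2$. The profile is not determined here for the remaining vectors, all of which have $a\ge3$.

Several ideas come from earlier work. The random graph $G$ below, the test by ascents in ``cold spots'', and the test by one long increasing run are Lalley's \cite{Lalley}. Sellke \cite{Sellke} bounded total variation by a truncated second moment over two copies of $G$. Here that step is replaced by an expansion of the density which needs no truncation. The passage from such an expansion to a continuum polymer follows the pattern of \cite{AKQ,CSZ1}, and the lognormal limit in case (B) is analogous to that of \cite{CSZ2}.

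Below, $C$ and $\delta$ are positive constants which depend only on $\vec p$ unless stated otherwise, and which may change from line to line. Two parameters are used throughout:
\[ B=n^\gamma\phi^{2k},\qquad c=n\rho^k,\qquad\mbox{so that } c^\gamma=B\Lambda^k . \]

\section{Expanding the Density}\label{expand}

This section bounds $\chi_n(k)$ by the solution of an integral equation in one variable.

Let $x$ be a word on $\{1,\dots,a\}$ of length $|x|\le k$, and put $p_x=\prod_j p_{x_j}$ and $L_x=np_x$. Set $J_\emptyset=[0,n)$, and divide $J_x$ from left to right into half-open intervals $J_{x1},\dots,J_{xa}$ of lengths $L_{x1},\dots,L_{xa}$. The $J_x$ with $|x|=k$ are called {\em piles}. The longest pile has length $c$.

Drop $n$ independent uniform points $\tau_1<\dots<\tau_n$ in $[0,n)$. Let $G$ be the set of $i$ for which $\tau_i$ and $\tau_{i+1}$ share a pile. A subset of $\{1,\dots,n-1\}$ is regarded as a subgraph of the path on $n$ vertices, and its components are called {\em blocks}. By the convolution rule, the inverse of the shuffled permutation can be sampled by choosing $G$, and then choosing uniformly among permutations which increase on each block of $G$. We work with this inverse. Reversing $\vec p$ does not change $d_n$ or $\chi_n$.

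Realize $U$ by the ranks of independent uniform variables $\xi_1,\dots,\xi_n$. Given $G$, the density with respect to $U$ is
\[ f_G=\prod_{{\rm blocks}\ Q}|Q|!\ 1\{\xi\mbox{ increases on }Q\}. \]
The unconditional density $f$ is the average of $f_G$ over $G$. Put $g_H=\sum_{H'\subseteq H}(-1)^{|H|-|H'|}f_{H'}$. Moebius inversion gives
\[ f=\sum_H a_Hg_H,\qquad a_H={\rm Prob}(H\subseteq G). \]
Suppose that the non-singleton blocks of $H$ have sizes $l_1,\dots,l_m$. Then $g_H$ is a product of $m$ independent mean zero factors. The $j$th depends only on the $\xi_i$ in the $j$th block, and has $L^2$ norm at most $2^{l_j}\sqrt{l_j!}$. The factor for a block $\{i,i+1\}$ is $\zeta_i={\rm sign}(\xi_{i+1}-\xi_i)$.

\begin{lemma}\label{orth}
For any real numbers $b_H$,
\[ \Big\|\sum_Hb_Hg_H\Big\|_2^2\ \le\ \nn{b}^2:=\sum_Hb_H^2\prod_j32^{l_j}l_j!. \]
\end{lemma}

\begin{proof}
Let $g_H=\sum_Ag_{H,A}$ be the orthogonal (Hoeffding) decomposition over sets $A$ of variables, and put $v(H)=\sum l_j$. The term $g_{H,A}$ vanishes unless the non-singleton blocks of $H$ cover $A$ and each of them meets $A$. Fix $A$, and assign each block of such an $H$ to its first element of $A$. Since $v(H)\ge|A|$, the sum over these $H$ satisfies
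\[ \sum_H8^{-v(H)}\le2^{-|A|}\Big(1+\sum_{l\ge2}l4^{-l}\Big)^{|A|}\le1. \]
By Cauchy-Schwarz, $\|\sum_Hb_Hg_{H,A}\|_2^2\le\sum_H8^{v(H)}b_H^2\|g_{H,A}\|_2^2$. Now sum over $A$.
\end{proof}

A {\em link} is a pair $u<v$ in one pile. A {\em chain} is a sequence of links $u_1<v_1<\dots<u_m<v_m$. Its {\em gaps} are the numbers $u_{j+1}-v_j$ for $0\le j\le m$, where $v_0=0$ and $u_{m+1}=n$. Let $q_t(i)=e^{-t}t^i/i!$, viewed as a vector in $\ell^2$.

Let $n_0,\dots,n_m$ count the singletons of $H$ before, between, and after its non-singleton blocks. The $\tau_i$ form a Poisson process conditioned to have $n$ points. Integrating over the first and last point of each block gives
\begin{equation}\label{chain}
a_H=\frac1{q_n(n)}\int_{\rm chains}\ \prod_{j=0}^mq_{u_{j+1}-v_j}(n_j)\prod_{j=1}^mq_{v_j-u_j}(l_j-2)\,du\,dv .
\end{equation}
Let $\varphi(t)$ be the vector with coordinates $(32^ll!)^{1/2}q_t(l-2)$ for $l\ge2$. Its norm $\omega(t)$ is at most $Ce^{Ct^2}$. For an interval $I$ which is a union of piles, and a function $g\ge0$, define
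\[ T_Ig(t)=\Big\|\int_{{\rm links\ in}\ I,\ u\ge t}2\,\omega(v-u)\,g(v)\,q_{u-t}\,du\,dv\Big\|_{\ell^2}. \]
The map $T_I$ is monotone, subadditive, and positively homogeneous. Iterating $h\mapsto1+T_Ih$ from $h=1$ produces a solution $h_I$ of $h=1+T_Ih$. It is the least function satisfying $h\ge1+T_Ih$. In particular $h_I\le\sum_{m\ge0}T_I^m1$.

Put $\alpha(I)=h_I(\inf I)$ and $\Gamma(I)=\sup h_I$. We omit $I$ when $I=[0,n)$, and use a star for the same objects built from the reversed vector $\vec p$. These definitions make sense for real $n>0$. Note that $J_x$ is a translate of the system with parameters $(L_x,k-|x|)$.

\begin{lemma}\label{rules}
\begin{enumerate}
\item[(i)] $\alpha(I)\le1+\Gamma(I)\,T_I1(\inf I)$. If $\sup T_I1\le1/2$ then $\Gamma(I)\le2$.
\item[(ii)] If $I$ is the union of consecutive intervals $I_1,\dots,I_N$, then $h_I\le\Gamma(I_j)\prod_{i>j}\alpha(I_i)$ on $I_j$. Hence $\Gamma(I)\le\max_j\Gamma(I_j)\prod_{i>1}\alpha(I_i)\le\prod_j\Gamma(I_j)^2$.
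\item[(iii)] A single pile of length $\ell$ has $\Gamma\le e^{C(1+\ell^2)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is immediate from the definitions. Convolution with $q_s$ contracts $\ell^2$, so $T_Ig(t)\le T_Ig(\inf I)$ for $t\le\inf I$. Thus when $N=2$, the function equal to $\alpha(I_2)h_{I_1}$ to the left of $I_2$, and to $h_{I_2}$ elsewhere, satisfies $h\ge1+T_Ih$. Part (ii) follows by induction. For (iii), use $\|q_s\|\le1$ and $\sum(v_j-u_j)^2\le\ell^2$ to get $T_I^m1\le C^me^{C\ell^2}\ell^{2m}/(2m)!$.
\end{proof}

\begin{prop}\label{bridge}
For $m\ge1$, the array $a^{(m)}$ of coefficients with $m$ non-singleton blocks satisfies
\[ \nn{a^{(m)}}\le C\sqrt{1+c}\ (m+1)^{3/2}2^{-m}(\alpha\alpha^*-1). \]
Consequently $\chi_n(k)\le C\sqrt{1+c}\,(\alpha\alpha^*-1)$.
\end{prop}

\begin{proof}
If the vectors $Y$ have non-negative coordinates, then expanding the square shows that
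\begin{equation}\label{pos}
\Big\|\int Y\otimes Y'\Big\|\le\Big\|\int\|Y'\|\,Y\Big\|
\end{equation}
for integrals against any positive measure. Let $\Psi_j$ be the integral of $\bigotimes_{i=1}^j(q_{u_i-v_{i-1}}\otimes\varphi(v_i-u_i))$ over chains with $j$ links, and put $\Psi_0=1$. Applying (\ref{pos}) one link at a time gives $\|\Psi_j\|\le2^{-j}T^j1(0)$. For $j\ge1$ this is at most $2^{-j}(\alpha-1)$.

Split (\ref{chain}) according to the index $j$ of the longest gap, and call its length $s$. Then $n\le(m+1)(1+c)(1+s)$. Since $\max_iq_s(i)\le C(1+s)^{-1/2}$,
\[ q_s(n_j)/q_n(n)\le C\sqrt{(m+1)(1+c)} . \]
The other factors form a {\em forward part} of $j$ links, read from $0$, and a {\em backward part} of $m-j$ links, read from $n$. The set $H$ is determined by the $l_i$ and the $n_i$ with $i\ne j$. So this portion of $a^{(m)}$ has norm at most $C\sqrt{(m+1)(1+c)}\,\|\Psi_j\|\,\|\Psi^*_{m-j}\|$. Sum over $j$, and then over $m$ using Lemma \ref{orth}.
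\end{proof}

Let $T^A$ denote $T$ with the integral restricted to $u-t\in A$. If (\ref{chain}) is restricted to chains in which a given gap of the forward or backward part lies in $A$, then the proof above applies with the corresponding $T$ replaced by $T^A$. This will be used in Section \ref{profile}.

\section{Upper Bounds on the Time to Uniform}\label{upper}

This section estimates $T$ and deduces the upper bounds in Theorem \ref{main}.

Let $\kappa$ be the measure whose density on a pile of length $\ell$ is $\ell$. Then $\kappa(J_x)=L_x^2\phi^{k-|x|}$. Put
\[ e_x=L_x^\gamma\phi^{2(k-|x|)},\qquad \mu_i=p_i^\theta/\phi^2,\qquad\nu_i=p_i^2/\phi . \]
Thus $e_x$ is the value of $B$ for the system $J_x$, and $\mu,\nu$ are probability vectors.

For $S\ge1$, let $\X(S)$ be the set of words which are minimal subject to ``$L_x\le S$ or $|x|=k$''. Their intervals partition $[0,n)$. Every non-empty word in $\X(S)$ has $L_x\ge S\min p_i$, so an interval of length $O(S)$ meets $O(1)$ of them. Because $\sum\mu_i=1$,
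\begin{equation}\label{cut}
\sum_y L_y^\theta\phi^{2(k-|y|)}=L_x^\theta\phi^{2(k-|x|)}
\end{equation}
whenever the $J_y$ partition $J_x$.

For $x\in\X(S)$, choose a random pile in $J_x$ by extending $x$ one letter at a time. Letters have law $\mu$ until the word belongs to $\X(\sqrt S)$, and law $\nu$ afterwards. Write $E_{x,S}$ for the expectation. At each step, every letter has conditional probability at least $\delta$.

A {\em scale} is a number $S\in\{1,4,16,\dots\}$ with $S\le\max(1,4n)$. Its {\em range} is $[S/4,S)$, or $[0,1)$ when $S=1$.

\begin{lemma}\label{energy}
If $g\ge0$ is constant on piles, then
\[ T^Ag(t)^2\le Ce^{Cc^2}\sum_S\ \sum_{x}\ e_x\,E_{x,S}(g^2). \]
Here $S$ runs over scales whose range meets $A$, and $x$ runs over the $O(1)$ words of $\X(S)$ with $J_x\cap[t,t+S)\neq\emptyset$.
\end{lemma}

\begin{proof}
Integrating out $v$ bounds $T^Ag(t)$ by $Ce^{Cc^2}\|\int_{t+A}q_{u-t}\,g(u)\kappa(du)\|$. Next,
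\[ \langle q_s,q_{s'}\rangle\le\max_i\sqrt{q_s(i)q_{s'}(i)}\ \sum_i\sqrt{q_s(i)q_{s'}(i)}\le\frac{C\,e^{-(\sqrt s-\sqrt{s'})^2/2}}{((1+s)(1+s'))^{1/4}} . \]
So the square of the last norm is at most $C\sum_j(g\kappa)(W_j)^2/(j+1)$, where $W_j=t+[j^2,(j+1)^2)$ and only those $W_j$ meeting $t+A$ are counted.

The windows $W_j$ belonging to scale $S$ have length and index $j+1$ of order $\sqrt S$. Each meets $O(1)$ of the intervals $J_y$ with $y\in\X(\sqrt S)$, so these $y$ may be treated separately. Let $\langle g^2\rangle_y$ be the $\kappa$-average of $g^2$ on $J_y$. If $L_y\le\sqrt S$, then $y$ contributes at most $CS^{-1/2}L_y^4\phi^{2(k-|y|)}\langle g^2\rangle_y$. Otherwise $y$ is a pile, and contributes at most $CL_y^3\langle g^2\rangle_y$. Since $3\le\theta<4$, both quantities are at most
\[ CS^{(3-\theta)/2}L_y^\theta\phi^{2(k-|y|)}\langle g^2\rangle_y . \]
Summing over the $y$ which extend $x$ gives $C(L_x/S)^{(\theta-3)/2}e_xE_{x,S}(g^2)$. Finally, $L_x/S\le1+c$.
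\end{proof}

Call a letter $i$ {\em light} if $p_i<\rho$, and let $D(x)$ count the light letters of $x$.

\begin{lemma}\label{kato}
\begin{enumerate}
\item[(a)] If $\Lambda<1$ and $c\le1$, then $(T1)^2\le CB$. If also $\epsilon n\ge1$, then $(T^{[0,\epsilon n]}1)^2\le CB\epsilon^\delta$.
\item[(b)] If $\Lambda=1$, then $e_x\le Br^{D(x)}$. If also $c\le1$, then $(T^A1)^2$ is at most $CB$ times the number of scales whose range meets $A$.
\item[(c)] If $\Lambda>1$, then $(T^{[s,\infty)}1)^2\le Ce^{Cc^2}c^\gamma(1+s)^{-\delta}$ for all $s\ge0$.
\item[(d)] If $p_1<\rho$ and $x\in\X(S)$ meets $[0,S)$, then $x=1^jx'$ with $|x'|\le C$ and $r^j\le C(1+c)(S/n)^\delta$. If also $\Lambda>1$ and $n\ge1$, then $T1(0)\le Ce^{Cc^2}n^{-\delta}$.
\end{enumerate}
\end{lemma}

\begin{proof}
One has $e_x=B\prod_j(p_{x_j}^\gamma/\phi^2)$. With Lemma \ref{energy} this gives (b). If $\Lambda<1$ it gives $e_x\le Bp_x^\delta\le B\min(1,S/n)^\delta$ for $x\in\X(S)$, and (a) follows.

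Let $\Lambda>1$. The longest pile in $J_x$ has length $c_x=L_x\rho^{k-|x|}\le cr^{D(x)}$, and $e_x=c_x^\gamma\Lambda^{-(k-|x|)}\le c_x^\gamma(c_x/L_x)^\delta$. For a scale $S$ and $x\in\X(S)$, either $S=1$ or $L_x\ge S/C$. Hence
\begin{equation}\label{super}
e_x\le C(1+c)\,c^\gamma r^{D(x)}S^{-\delta},
\end{equation}
which proves (c).

For (d), let $j\le k$ be maximal with $np_1^j>S$, taking $j=0$ if there is no such $j$. Then $x$ begins with $1^j$. If $j<k$ then $np_1^j\le CS$, which gives both claims about $x$. If $j=k$ then $x'$ is empty and $r^k\le\rho^{\delta k}=(c/n)^\delta$. The last assertion follows from (\ref{super}) by summing over scales.
\end{proof}

In most cases Lemma \ref{kato} makes $\sup T1$ small. The next two propositions handle the cases where it does not.

\begin{prop}\label{hardy}
Suppose $\Lambda=1$ and $p_1<\rho$. There are $\epsilon,A>0$ such that $\alpha\le1+A\sqrt B$ for all $n>0$ and $k\ge0$ with $B\le\epsilon$.
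\end{prop}

\begin{proof}
Take $\epsilon\le1$, so that $c\le1$, and induct on $k$. The part of $[0,n)$ to the right of a pile $J_z$ is the union of the $J_y$ with $y=z_1\cdots z_ji$, where $0\le j<k$ and $i>z_{j+1}$. Such a $y$ has $e_y\le Br^{D(z_1\cdots z_j)}$. By Lemma \ref{rules} and induction, on $J_z$ we have
\[ h\le g(z):=C\exp\big(aA\sqrt\epsilon\ Y(z)\big),\qquad Y(z)=\sum_{j=0}^{k-1}r^{D(z_1\cdots z_j)/2}. \]

Let $x\in\X(S)$ meet $[0,S)$. The letter $1$ is light, so by Lemma \ref{kato}(d) the prefixes of $x$ contribute at most $C$ to $Y$. Each later letter is light with conditional probability at least $\delta$. So under $E_{x,S}$, the variable $Y$ is stochastically dominated by $C+\sum_{d\ge0}r^{d/2}Y_d$, with $Y_d$ independent geometric variables of parameter $\delta$. Hence there is $\eta>0$, depending only on $\vec p$, such that $E_{x,S}(g^2)\le C$ whenever $A\sqrt\epsilon\le\eta$.

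Lemmas \ref{energy} and \ref{kato}(b),(d) now give $\alpha\le1+Tg(0)\le1+C\sqrt B$, with $C$ independent of $A$. Choose $A=C$, and then choose $\epsilon$.
\end{proof}

\begin{prop}\label{tower}
Suppose $\Lambda>1$ and $\rho$ is attained only once. Then for all $n>0$ and $k\ge0$,
\[ \Gamma\le\exp\exp\big(C(1+c)^{1/\log_2(1/r)}\big). \]
\end{prop}

\begin{proof}
Let $\star$ be the letter with $p_\star=\rho$, and let $\circ$ be a letter with $p_\circ=r\rho$. By Lemma \ref{kato}(c), there is $\epsilon\in(0,1]$ such that $c\le\epsilon$ implies $\Gamma\le2$. Let $F_d$ be the supremum of $\log\Gamma$ over all $(n,k)$ with $c\le\epsilon r^{-d}$. Consider a system with $\epsilon<c\le\epsilon r^{-d}$.

The interval $[0,n)$ consists of the pile $\star^k$ and the {\em side intervals} $J_y$, where $y=\star^{k-i-1}j$ with $j\ne\star$ and $0\le i<k$. Piles in $J_y$ have length at most $rc$, so $\log\Gamma(J_y)\le F_{d-1}$.

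Fix $\eta\in(0,1)$ with $p_\circ^\eta\ge\sqrt\rho$. For each $y$, let $w$ be $y$ followed by $\lfloor\eta i\rfloor$ copies of $\circ$, and put $z_y=\inf J_w$. Piles in $J_w$ have length at most $cr^{\eta i}$, and $L_w\ge\rho^{-i/2}/C$. Applying Lemma \ref{kato}(c) to $J_w$ and to $[0,n)$ gives
\[ T1(z_y)\le T_{J_w}1(z_y)+T^{[L_w,\infty)}1(z_y)\le Ce^{Cc^2-\delta i}. \]

Cut $[0,n)$ at all the points $z_y$. Each piece lies in the union of at most two side intervals and the pile $\star^k$. By Lemma \ref{rules}(ii),(iii), each piece has $\log\Gamma\le X:=C(1+F_{d-1}+c^2)$. By Lemma \ref{rules}(i),(ii),
\[ \log\Gamma\le X+a\sum_{i\ge0}\log\big(1+Ce^{X+Cc^2-\delta i}\big)\le CX^2 . \]
Thus $F_d\le C(F_{d-1}+r^{-2d})^2$. The numbers $F'_d=F_d+r^{-2d-2}$ therefore satisfy $F'_d\le C(F'_{d-1})^2$, and so $F_d\le\exp(C2^d)$. Take the least $d\ge0$ with $c\le\epsilon r^{-d}$.
\end{proof}

\noindent{\sc Proof of the upper bounds in Theorem \ref{main}:}
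Let $k=\lceil t_n\rceil+s$, with $s$ large and fixed. By Proposition \ref{bridge}, it suffices to bound $\alpha-1$ and $\alpha^*-1$. The arguments for the two are the same.

If $\Lambda<1$, or in cases (B) and (C), parts (a), (b), (c) of Lemma \ref{kato} respectively give $\sup T1\le Ce^{-\delta s}$. Then $\Gamma\le2$ and $\alpha-1\le Ce^{-\delta s}$. In case (A) with $\Lambda=1$, Proposition \ref{hardy} gives the same bound on $\alpha-1$. In case (C) with $\rho\notin\{p_1,p_a\}$, Lemma \ref{kato}(d) improves it to $\alpha-1\le Cn^{-\delta}$.

In case (D), $c\le\rho^s(\log\log n)^{\log_2(1/r)}$. If $s$ is large enough, Proposition \ref{tower} gives $\Gamma\le e^{\sqrt{\log n}}$ for large $n$. By Lemma \ref{kato}(d), $\alpha-1\le\Gamma\cdot T1(0)\le n^{-\delta+o(1)}$. $\Box$

\section{Lower Bounds on the Time to Uniform}\label{lower}

This section gives tests which distinguish the shuffled deck from a uniform one. Throughout, $k=\lfloor t_n\rfloor-s$ with $s$ fixed, and $n\to\infty$. We use the fact that increasing functions of distinct coordinates of a multinomial vector are non-positively correlated \cite{JP}.

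The first test looks for many short increasing runs whose positions are cheap to describe.

\begin{lemma}\label{runs}
There is an absolute constant $\ell_0$ with the following property. Suppose $M$ piles of a common length $\ell\ge\ell_0$ have left endpoints $z_1<\dots<z_M$, and put $z_0=0$. If
\[ \frac1M\sum_{j=1}^M\log(2+z_j-z_{j-1})\le\ell, \]
then $d_n(k)\ge1-6/M$.
\end{lemma}

\begin{proof}
Let $\Delta_j$ count the points in $[z_{j-1},z_j)$. The sum $\sum_j\Delta_j/(2+z_j-z_{j-1})$ has mean and variance at most $M$, so it is at most $2M$ with probability at least $1-1/M$. In that event $\log x\le x-1$ gives
\begin{equation}\label{kraft}
\prod_j(2+\Delta_j)^2\le e^{(2\ell+4)M}.
\end{equation}
Each of the $M$ piles holds at least $\ell/2$ points with probability at least $3/4$. So at least half of them do, with probability at least $1-4/M$.

Hence, with probability at least $1-5/M$, the permutation has the following property. For some vector $\Delta$ of non-negative integers satisfying (\ref{kraft}), there are at least $M/2$ disjoint increasing runs of length $\lceil\ell/2\rceil$, each starting at one of the positions $\Delta_1+\dots+\Delta_j+1$.

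Since $\sum_{i\ge2}i^{-2}<1$, at most $e^{(2\ell+4)M}$ vectors satisfy (\ref{kraft}). So under $U$ the property has probability at most $e^{(2\ell+4)M}2^M(\lceil\ell/2\rceil!)^{-M/2}$. This is at most $2^{-M}$ for large $\ell$.
\end{proof}

\noindent{\sc Proof of the lower bound in case (C):}
Here $c\ge\rho^{-s}$. If $p_1=\rho$, then the first $\lceil c/2\rceil$ entries increase with probability at least $1-4/c$. Under $U$ this has probability $1/\lceil c/2\rceil!$, and the bound follows. The case $p_a=\rho$ is symmetric.

If $\rho$ is attained $m\ge2$ times, use the $M=m^k$ piles of length $c$. At most $m^{k-j+1}$ consecutive pairs of them have a longest common prefix of length $k-j$, and such a pair is at distance at most $c\rho^{-j}$. Also $z_1\le c\rho^{-k}$. So the average in Lemma \ref{runs} is at most $\log(2+c)+C$. For $s$ large and fixed, the lemma gives $d_n(k)\to1$. $\Box$

\vspace{2ex}
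\noindent{\sc Proof of the lower bound in case (D):}
Use the letters $\star,\circ$ from Proposition \ref{tower}. For $d\ge1$ put $N_d=2^{2^{d-1}+1}$. A {\em segment of level $d$} is a word of length $N_d$ with one $\circ$ and all other letters $\star$. There are $N_d$ such segments. Put
\[ H_d=N_1+\dots+N_d\le2N_d,\qquad M_d=N_1\cdots N_d=2^{2^d+d-1},\qquad M_0=1. \]
Note that $N_d/M_{d-1}=2^{3-d}$. Let $d_*$ be maximal with $2N_{d_*}\le k$. Then $M_{d_*}\ge k/4$ and $d_*=\log_2\log\log n+O(1)$.

Consider the $M_{d_*}$ piles whose words are $\star^{k-H_{d_*}}$ followed by segments of levels $d_*,d_*-1,\dots,1$. They all have length $\ell=cr^{d_*}\ge\rho^{-s}/C$. At most $M_{d_*}/M_{d-1}$ consecutive pairs first differ in the segment of level $d$, and such a pair is at distance at most $\ell C^{H_d}$. So the average in Lemma \ref{runs} is at most
\[ \log(2+\ell)+C\sum_{d\ge1}\frac{H_d}{M_{d-1}}+\frac{\log(2+n)}{M_{d_*}}\le\log(2+\ell)+C. \]
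For $s$ large and fixed, the lemma gives $d_n(k)\to1$. $\Box$

\vspace{2ex}
The remaining cases use a weighted form of Lalley's cold spot test.

\vspace{2ex}
\noindent{\sc Proof of the lower bound in cases (A) and (B):}
Here $c$ is bounded as $n\to\infty$. We first choose some words, called {\em hosts}. In case (A) the only host is the empty word. In case (B) assume $p_1=\rho$, and take as hosts the words $1^j2$ with $j$ even and $n\rho^j\ge\sqrt n$.

All hosts $x$ have the same value of $e_x$, which is of order $B$. They satisfy $L_x\ge\sqrt n/C$ and $J_x\subseteq[0,CL_x]$. The sum $\Sigma=\sum_xe_x$ over hosts is of order $\phi^{-2s}$.

Let $y$ range over the words of $\X(\sqrt{L_x})$ which extend a host $x$. Then $L_y\asymp\sqrt{L_x}$. Put $\eta_y=\kappa(J_y)/L_y$. By (\ref{cut}), for each host,
\begin{equation}\label{host}
\sum_{y\ {\rm extends}\ x}\eta_y^2L_y\asymp e_x .
\end{equation}
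Define
\[ b(i)=\sum_y\eta_y\,e^{-|i-\inf J_y|/L_y},\qquad V=\sum_{i=1}^{n-1}b(i)\zeta_i, \]
where $\zeta_i=\pm1$ according as the observed permutation has an ascent or a descent at $i$. Within a host, the exponentials have comparable widths and are spaced at least a constant multiple of that width apart. Different hosts are separated by at least $n^{1/4}/C$ times their widths. Hence (\ref{host}) gives $\|b\|^2\le C\Sigma$. Under $U$, the statistic $V$ has mean $0$ and variance at most $3\|b\|^2$.

Now consider the shuffled deck, and condition on $G$. If $i\in G$ then $\zeta_i=1$. The other $\zeta_i$ form a $1$-dependent sequence, so ${\rm Var}(V|G)\le3\|b\|^2$. If $i\notin G$ separates blocks of sizes $l$ and $l'$, then
\[ E(\zeta_i|G)=2\Big/\binom{l+l'}{l}-1\ \ge\ -\frac{\min(l-1,3)+\min(l'-1,3)}3 . \]
So the loss at $i$ can be charged, in units of $1/3$, to edges of these two blocks within distance $3$ of $i$. Each edge is charged at most twice, and $b(i+1)/b(i)\to1$ uniformly. Thus for large $n$,
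\[ E(V|G)\ge\frac14\sum_{i\in G}b(i). \]

It remains to bound this sum from below. For a host $x$, put
\[ Y_x=\sum_{y\ {\rm extends}\ x}\eta_y\cdot\#\{\mbox{piles in $J_y$ of length at most $1$ with at least two points}\}. \]
Piles of length at most $1$ carry at least half of $\kappa(J_y)$ for large $n$. Indeed, if there are longer piles then $\Lambda=1$, and they have boundedly many light letters, while $k-|y|\to\infty$. So $EY_x\ge e_x/C$ by (\ref{host}). Also ${\rm Var}(Y_x)\le(\max\eta_y)EY_x$, and $\max\eta_y\le C\sqrt{e_x}\,n^{-1/8}=o(e_x)$. Hence $Y_x\ge e_x/C$ with probability $1-o(1)$.

Fix $A\ge1$. By the usual maximal inequality for the uniform empirical process, with probability at least $1-C/A^2$ the number of points in $[0,t)$ is within $A\sqrt{L_x}$ of $t$ for all $t\in J_x$. In that event, each pile counted in $Y_x$ supplies its own edge $i\in G$ with $b(i)\ge e^{-CA}\eta_y$. By Markov's inequality, both events hold for at least half of the hosts with probability at least $1-C/A^2-o(1)$. With this probability,
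\begin{equation}\label{signal}
\sum_{i\in G}b(i)\ge e^{-CA}\Sigma/C.
\end{equation}
Chebyshev's inequality, applied under both measures, gives
\[ \liminf_n d_n(k)\ge1-C/A^2-Ce^{CA}\phi^{2s}. \]
Let $s\to\infty$ and then $A\to\infty$. $\Box$

\vspace{2ex}
This completes the proof of Theorem \ref{main}.

\section{Limit Profiles}\label{profile}

This section computes $d_n(k)$ inside the window. We begin with some reductions common to the three theorems. In this section, constants may also depend on $m$ and on the bound for $|k-t_n|$.

The {\em cost} of a set of chains is the norm $\nn{\cdot}$ of its contribution to (\ref{chain}). The integrand is non-negative, so passing to a subset does not increase the cost. By Lemma \ref{orth}, discarding a set of chains changes $f$ in $L^2$ by at most its cost.

Suppose that $c$, $\Gamma$ and $\Gamma^*$ are bounded. By Proposition \ref{bridge}, $f$ is bounded in $L^2$, and the terms with $m>M$ are small for large $M$, uniformly in $n$. So it suffices to approximate the terms with a fixed $m$.

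Suppose also that $c\to0$. The coordinates of $\varphi(t)$ with $l\ge3$ have norm at most $Ct\,\omega(t)$ for $t\le1$. So blocks of size at least $3$ may be discarded. What remains is
\begin{equation}\label{poly}
\sum a(i_1,\dots,i_m)\,\zeta_{i_1}\cdots\zeta_{i_m},\qquad i_{j+1}\ge i_j+2,
\end{equation}
and errors in the coefficients may be measured in $\ell^2$.

Under $U$ the $\zeta_i$ are bounded, centered and $1$-dependent, with $E\zeta_i\zeta_{i+1}=-1/3$. The central limit theorem for $1$-dependent arrays gives the following.
\begin{quote}
$(*)$ If $\|b\|$ is bounded, $\max|b(i)|\to0$, and $\|b(\cdot+1)-b\|\to0$, then $\sum b(i)\zeta_i$ is asymptotically normal with mean $0$ and variance $\|b\|^2/3$.
\end{quote}

To state the first theorem, let $\bar J_x=J_x/n\subseteq[0,1)$, which makes sense for every finite word. Let $\mu$ and $\nu$ also denote the measures on $[0,1]$ which give $\bar J_x$ the masses $\mu_x=\prod\mu_{x_j}$ and $\nu_x=\prod\nu_{x_j}$. Let $\nu'$ be the restriction of $\nu\times\nu$ to pairs lying in different intervals among $\bar J_1,\dots,\bar J_a$. Put $\bar m=\sum\mu_i\log(1/p_i)$.

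If the $\log p_i$ generate a dense subgroup of $\mathbb R$, let $\mathfrak m$ be Lebesgue measure. If they generate $\lambda\mathbb Z$ with $\lambda>0$, fix $u_0$ and let $\mathfrak m$ be $\lambda$ times counting measure on $u_0+\lambda\mathbb Z$. Define a measure $R$ on $\mathbb R$ by
\[ \int\psi\,dR=\frac1{\bar m}\int\hat\psi\,d\mathfrak m,\qquad\hat\psi(u)=e^{(4-\theta)u}\int\psi\big(e^u(t-t')\big)\,\nu'(dt,dt'). \]
In the dense case a change of variables gives the Riesz kernel
\[ R(dz)=\Big(\frac1{2\bar m}\int|t-t'|^{\theta-4}\,d\nu'\Big)|z|^{3-\theta}dz. \]

Let $W$ be the centered Gaussian noise on $[0,1]\times\mathbb R$ with
\[ E\,W(F)^2=\frac1{12}\int F(t,y)F(t,y+z)\,dy\,R(dz)\,\mu(dt). \]
It has independent increments in $t$. Let $\pi_m({\bf t},{\bf y})$ be the joint density at ${\bf y}$ of a standard Brownian bridge at the times $t_1<\dots<t_m$. Using iterated stochastic integrals as in \cite{Dalang}, put
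\[ Z_\beta=1+\sum_{m\ge1}\beta^m\int_{0<t_1<\dots<t_m<1}\pi_m({\bf t},{\bf y})\,W(dt_1,dy_1)\cdots W(dt_m,dy_m). \]
This is the partition function of a continuum directed polymer in the environment $W$.

\begin{theorem}\label{polymer}
Let $\Lambda<1$. Suppose $n\to\infty$ along a sequence with $n^\gamma\phi^{2k}\to\beta^2\in(0,\infty)$. In the lattice case, suppose also that $\frac12\log n\to u_0$ modulo $\lambda$. Then the series for $Z_\beta$ converges in $L^2$, the density $f$ converges in law to $Z_\beta$, and
\[ d_n(k)\to\tfrac12E|Z_\beta-1|. \]
\end{theorem}

\begin{proof}
Here $c\to0$. For a large fixed $j$, every word $x$ of length $j$ has $e_x\le B\Lambda^j$, so $\Gamma(J_x)\le2$ by Lemma \ref{kato}(a). By Lemma \ref{rules}(ii), $\Gamma$ is bounded, and so is $\Gamma^*$. Thus the reductions above apply.

{\em Step 1: a renewal limit.} We claim that for continuous $\Theta$ with compact support,
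\begin{equation}\label{renew}
n^{(4-\theta)/2}\int\Theta\big(t,\sqrt n(t-t')\big)\,\nu(dt)\nu(dt')\to\int\Theta\,d\mu\,dR .
\end{equation}
It suffices to treat $\Theta(t,z)=1_{\bar J_w}(t)\psi(z)$, with $\psi\ge0$ continuous and compactly supported.

First, $\hat\psi$ decays exponentially in both directions. At $-\infty$ this holds because $\theta<4$. For $+\infty$, note that $\nu_i^2=\mu_ip_i^{4-\theta}$, so $\nu_i\le p_i^d$ for all $i$ and some $d>(4-\theta)/2$. Hence $\nu[0,\epsilon]$ and $\nu[1-\epsilon,1]$ are $O(\epsilon^d)$. It follows that $\nu'\{|t-t'|\le\epsilon\}=O(\epsilon^{2d})$, which gives the decay. Being continuous, $\hat\psi$ is directly Riemann integrable.

Now classify pairs $(t,t')$ by their longest common prefix $x$. Since $\nu_x^2=\mu_xp_x^{4-\theta}$, the left side of (\ref{renew}) is
\[ \sum_{x\ {\rm extends}\ w}\mu_x\,\hat\psi\big(\tfrac12\log n-\log(1/p_x)\big)+o(1). \]
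This is a renewal sum for steps equal to $\log(1/p_i)$ with probability $\mu_i$. By the key renewal theorem (Section XI.1 of \cite{Feller}), it tends to $\mu_w\bar m^{-1}\int\hat\psi\,d\mathfrak m$. This proves (\ref{renew}).

{\em Step 2: linear terms.} Let $\tilde\kappa$ have density at $u$ equal to the distance from $u$ to the right end of its pile. It gives each pile half of its $\kappa$-mass. For a function $F(t,y)$ put
\[ b^F(i)=n^{-1/2}\int F\Big(\frac un,\frac{i-u}{\sqrt n}\Big)\tilde\kappa(du),\qquad X_n(F)=\sum_ib^F(i)\zeta_i . \]
By (\ref{cut}), $n^{-1/2}\sum_{y\in\X(\sqrt n)}\kappa(J_y)^2\le CB$. Hence
\begin{equation}\label{dom}
|F(t,y)|\le\epsilon e^{-|y|}\quad\mbox{implies}\quad\|b^F\|\le C\epsilon\ \mbox{ and }\ \max|b^F|\le C\epsilon n^{-1/4}.
\end{equation}

Let $F$ be continuous with compact support in $(0,1)\times\mathbb R$. By (\ref{dom}) and uniform continuity, $b^F$ satisfies the hypotheses of $(*)$. With $\Theta(t,z)=\int F(t,y)F(t,y+z)\,dy$, a Riemann sum approximation gives
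\[ \|b^F\|^2=n^{-1/2}\int\Theta\Big(\frac un,\frac{u-u'}{\sqrt n}\Big)\tilde\kappa(du)\tilde\kappa(du')+o(1). \]
Up to moving mass within piles, which have length $o(1)$, the measure $\tilde\kappa$ is $n^2\phi^k/2$ times the dilation of $\nu$ by $n$. So (\ref{renew}) gives $\|b^F\|^2\to(\beta^2/4)\int\Theta\,d\mu\,dR$. By $(*)$ and linearity, the $X_n(F)$ converge jointly in law to the $\beta W(F)$. The same computation shows that the form defining $W$ is non-negative.

{\em Step 3: terms of degree $m$.} Write $t_j=u_j/n$ and $y_j=(i_j-u_j)/\sqrt n$, with $t_0=0$ and $t_{m+1}=1$. Let $\varrho_\epsilon({\bf t})\in[0,1]$ be continuous, equal to $0$ if some $t_{j+1}-t_j\le\epsilon$, and equal to $1$ if all of these differences are at least $2\epsilon$. By Lemma \ref{kato}(a), inserting $\varrho_\epsilon$ in (\ref{chain}) costs $O(\epsilon^\delta)$.

On the support of $\varrho_\epsilon$, the local limit theorem and tail bounds for the Poisson distribution show that the integrand of $a(i_1,\dots,i_m)$, including the factor $1/q_n(n)$, is uniformly
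\[ n^{-m/2}\big(\pi_m({\bf t},{\bf y})+o(1)\,e^{-\sum|y_j|}\big). \]
Integrating out the $v_j$ produces $\prod\tilde\kappa(du_j)$.

By a partition of unity, $\varrho_\epsilon\pi_m$ can be approximated within any multiple of $e^{-\sum|y_j|}$ by a finite sum of products $\prod_jF_j(t_j,y_j)$. The $F_j$ can be taken as in Step 2, with disjoint and increasing time supports. By (\ref{dom}), both errors are small in $\ell^2$. For large $n$, such a product contributes exactly $\prod_jX_n(F_j)$ to (\ref{poly}). This converges in law to $\beta^m\prod_jW(F_j)$, which is $\beta^m$ times the iterated integral of the product.

It remains to remove the approximations on the limiting side. The $L^2$ norm of an iterated integral is dominated by that of any larger absolute kernel, since $R\ge0$. By Step 2, (\ref{dom}) and monotone convergence, it is finite for the kernel $e^{-\sum|y_j|}$. Step 2 then shows that the iterated integral of $\beta^m\varrho_\epsilon\pi_m$ has norm at most $\liminf\nn{a^{(m)}}$. By monotone convergence the same holds for $\beta^m\pi_m$. This bound is summable by Proposition \ref{bridge}, so the series for $Z_\beta$ converges in $L^2$, and $\varrho_\epsilon$ may be removed by dominated convergence.

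Hence $f$ converges in law to $Z_\beta$. Since $f$ is bounded in $L^2$, also $E|f-1|\to E|Z_\beta-1|$.
\end{proof}

In case (B) the signal is spread over about $\log n$ scales, and the profile is Gaussian. Let $\Phi$ be the standard normal distribution function.

\begin{theorem}\label{critical}
In case (B), let $k=t_n+O(1)$ and put $\sigma^2=\frac13\sum_i{\rm Prob}(i\in G)^2$. Then $\sigma^2\asymp n^\gamma\phi^{2k}\log n$, and
\[ d_n(k)=2\Phi(\sigma/2)-1+o(1). \]
\end{theorem}

\begin{proof}
Here $B\log n$ is of order $1$, and $c\to0$. The upper bound on $\sigma^2$ follows from Lemma \ref{kato}(b) and the proof of Proposition \ref{bridge} with $m=1$. The lower bound follows from (\ref{signal}) by taking expectations and using Cauchy-Schwarz.

Fix an integer $K$. Put $A_1=[0,n^{1/K})$ and $A_j=[n^{(j-1)/K},n^{j/K})$ for $2\le j\le K$. Write $T_j=T^{A_j}$. By Lemma \ref{kato}(b), $T_j1\le CK^{-1/2}$ for large $n$.

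{\em Step 1: gaps increase.} We claim that $\sup T_jT_{j'}1\to0$ when $j'<j$. Let $g$ be the bounded function whose value on each pile is the supremum of $T_{j'}1$ there. Let $S$ be a scale whose range meets $A_j$, so that $S\ge n^{j'/K}$, and let $x\in\X(S)$. Fix an integer $D$.

Since $k-|x|$ is of order $\log n$, with probability $1-o(1)$ under $E_{x,S}$ the random pile begins with a word $w1$, where $|x|\le|w|\le|x|+\sqrt{\log n}$ and $D(w)\ge D$. Start from a point of such a pile. Links inside $J_w$ contribute at most $Ce_w\log n\le Cr^D$ to $(T_{j'}1)^2$. Links outside $J_w$ have gaps between $p_aL_w\ge Se^{-C\sqrt{\log n}}$ and $S$. These cover $O(\sqrt{\log n})$ scales, and so contribute $o(1)$. Thus $E_{x,S}(g^2)\le Cr^D+o(1)$. As $D$ is arbitrary, the claim follows from Lemma \ref{energy}.

By subadditivity and the claim, for fixed $m$,
\[ T^m1\le\binom{m+K-1}{m}(CK^{-1/2})^m+o(1), \]
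where $C$ does not depend on $m$ or $K$. Choosing first $K$ and then $m$ makes the right side at most $1/2$. So $h\le\sum_mT^m1$ is bounded, as is $h^*$, and the reductions above apply.

{\em Step 2: factorization.} Now fix $m$ and let $K$ be large. In the forward and backward parts of a chain, discard the following:
\begin{itemize}
\item a gap in a lower $A_j$ than the preceding gap, at cost $o(1)$ by Step 1;
\item a gap in the same $A_j$ as the preceding gap, at cost $O(K^{-1/2})$ by (\ref{pos});
\item a gap which is less than $1$, or whose logarithm to base $n$ is within $2K^{-2}$ of a multiple of $1/K$, at cost $O(K^{-1/2})$ by Lemma \ref{kato}(b).
\end{itemize}
Put $I_j=[n^{(j-1)/K+K^{-2}},\,n^{j/K-K^{-2}}]$. In every remaining chain, each link has $u\in I_j$ or $n-v\in I_j$ for some $j$, and each of these $2K$ conditions is met by at most one link. So at cost $O(K^{-1/2})+o(1)$, we may restrict (\ref{chain}) to all chains with this property.

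The positions of successive links, measured from the nearer end, now differ by a factor of at least $n^{2/K^2}$. Suppose that each link and its index $i$ satisfy $|i-u|\le\sqrt{\min(u,n-u)}\,\log n$. Then by Stirling's formula, the integrand is $1+o(1)$ times a product with one factor per link. The factor is $q_u(i-1)$ for a link on the left, and $q_{n-v}(n-i-1)$ for a link on the right. If the inequality fails for some link, both the integrand and the product are smaller than every power of $n$.

So up to these errors, (\ref{poly}) is the $m$th elementary symmetric function of $2K$ linear forms $X_j=\sum_i b_j(i)\zeta_i$. Here $b_j$ is the integral of the one-link factor over the links meeting the $j$th condition, truncated as above. The $b_j$ have separated supports, so the $X_j$ are independent. They satisfy $\|b_j\|^2\le C/K$ and $\max b_j\le c$, and they vary slowly, so $(*)$ applies. The case $m=1$ shows that $\sum_j\|b_j\|^2/3=\sigma^2+O(K^{-1/2})+o(1)$.

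The elementary symmetric function of degree $m$ has squared norm at most $C^m/m!$, with $C$ independent of $m$ and $K$. Hence $\|f-\prod_j(1+X_j)\|_2\to0$ as $n\to\infty$ and then $K\to\infty$. Pass to a subsequence along which $\sigma$ converges. In the same order of limits, the product converges in law to $e^{\sigma{\cal N}-\sigma^2/2}$, where ${\cal N}$ is standard normal. Finally, $\frac12E|e^{\sigma{\cal N}-\sigma^2/2}-1|=2\Phi(\sigma/2)-1$.
\end{proof}

In the last setting, only boundedly many cards at one end matter. Suppose $p_1=\rho$, and let $c_0>0$. Divide $[0,\infty)$ into consecutive piles indexed by the left-infinite words $\cdots111w$ in lexicographic order, with lengths $c_0\prod_j(p_{w_j}/\rho)$. Give independent uniform labels to the points of a rate one Poisson process on $[0,\infty)$, and sort the labels increasingly within each pile. Let $\Delta_N(c_0)$ be the total variation distance from uniform of the relative order of the first $N$ labels. It increases with $N$. Call its limit $\Delta(c_0)$.

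\begin{theorem}\label{boundary}
Suppose $\Lambda>1$ and $p_1>p_i$ for all $i>1$. If $n\to\infty$ with $n\rho^k\to c_0\in(0,\infty)$, then $d_n(k)\to\Delta(c_0)$.
\end{theorem}

\begin{proof}
By Proposition \ref{tower}, $\Gamma$ and $\Gamma^*$ are bounded, so we may fix $m$. Since $p_a<\rho$, Lemma \ref{kato}(d) shows that chains with a non-empty backward part cost $o(1)$. By Lemma \ref{kato}(c), chains with a forward gap longer than $s$ cost $O(s^{-\delta})$.

In the remaining chains, all links and forward gaps have bounded length. The vectors $q_t$ and $\varphi(t)$ have uniformly small tails for bounded $t$. So the contribution of these chains to sets $H\not\subseteq\{1,\dots,N-1\}$ tends to $0$ as $N\to\infty$, uniformly in $n$. For all other $H$, the function $g_H$ depends only on the relative order of $\xi_1,\dots,\xi_N$. Letting $f_N$ be the conditional expectation of $f$ given this order, we obtain
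\[ \lim_{N\to\infty}\limsup_{n\to\infty}\|f-f_N\|_2=0. \]

Now $f_N$ is the density of the relative order of the first $N$ entries after shuffling. On bounded sets, the piles converge to those of the infinite model, and the points $\tau_i$ converge to a Poisson process. Hence $\frac12\|f_N-1\|_1\to\Delta_N(c_0)$ for each $N$. Let $N\to\infty$.
\end{proof}

{\bf Remarks}

\begin{enumerate}
\item When all the $p_i$ are equal, $\mu$ and $\nu$ are Lebesgue measure, and by (\ref{renew}) so is $R$. Then $W$ does not depend on the space variable, and $Z_\beta=\exp(\beta{\cal N}/\sqrt{12}-\beta^2/24)$ with $\beta=\lim n^{3/2}a^{-k}$. Theorem \ref{polymer} becomes the formula $2\Phi(\beta/(4\sqrt3))-1$ of Bayer and Diaconis \cite{BD}. For unequal $p_i$ we know no closed form for $E|Z_\beta-1|$.

\item For $a=2$, Theorems \ref{polymer}, \ref{critical} and \ref{boundary}, together with reversal of $\vec p$, cover every bias. According to the numerics in \cite{Sellke}, the value $\Lambda=1$ occurs at $\rho\approx.72$.

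\item Theorem \ref{main} has no exceptions, but three profiles are left open: $\Lambda=1$ with $\rho\notin\{p_1,p_a\}$, case (C) with a repeated maximum, and case (D). When $\Lambda>1$ and $\rho\notin\{p_1,p_a\}$, the whole passage from $1-o(1)$ to $o(1)$ takes a bounded number of shuffles. It would be interesting to know whether one or two shuffles always suffice for it.
\end{enumerate}

\end{document}
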